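\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\fol}{\mathcal{F}}
\newcommand{\gol}{\mathcal{G}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\MM}{\mathcal{M}}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\dv}{div}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\begin{document}

\title[Meromorphic solutions on threefolds]{Vector fields with meromorphic solutions on projective threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 34M05, 37F75; Secondary 14E30, 32M25, 34M55.}
\keywords{Meromorphic solutions; complete vector fields; invariant fibrations; minimal models of foliations; abundance}

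\begin{abstract}
Let $X$ be a rational vector field on a complex projective threefold. We prove that if the integral curves of $X$ given by meromorphic maps on $\C$ fill a non-pluripolar set, then either $X$ preserves a fibration or it is birationally a constant vector field on a simple abelian threefold. In particular, every rational vector field on $\C^3$ with meromorphic solutions admits a non-constant rational function $u$ such that $X(u)=au+b$ for some constants $a,b$, and hence reduces to a system of order two. If $X$ is a complete polynomial vector field, then $u$ can be chosen to be a polynomial.
\end{abstract}

\maketitle

\section{Introduction}

The search for new functions among the meromorphic solutions of algebraic differential equations was undertaken by Painlev\'e in order two and continued by Chazy and Garnier in order three. In geometric language, an autonomous system of order $n$ is a rational vector field $X$ on a projective manifold $M$ of dimension $n$. The basic question is whether the existence of meromorphic solutions forces such a system to split into systems of lower order. In dimension two it does, with abelian surfaces as the only exception, by the work of Brunella \cite{Br1}, Guillot--Rebelo \cite{GR}, and Guillot \cite{G3}. The purpose of this paper is to prove the same in dimension three.

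A point of $M$ is \emph{regular} if $X$ is holomorphic and non-zero there. The solution through a regular point is \emph{meromorphic} if it extends to a holomorphic map from $\C$ to $M$, that is, if its affine coordinates are meromorphic functions on $\C$. We denote by $\MM$ the set of regular points whose solution is meromorphic. We say that $X$ \emph{preserves a fibration} if there is a dominant rational map $M\dashrightarrow B$, with $0<\dim B<\dim M$, sending $X$ to a rational vector field on $B$, possibly zero. Equivalently, the derivation $X$ preserves a subfield of $\C(M)$ whose transcendence degree is neither $0$ nor $\dim M$.

Our main results are Theorems~A, B, and~C below.

\vspace{0.2cm}

\noindent {\bf Theorem A}. {\sl Let $X$ be a rational vector field on a projective manifold $M$ of dimension~$3$, and assume that $\MM$ is not pluripolar. Then one of the following holds:
\begin{itemize}
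\item $X$ preserves a fibration.
\item $M$ is birational to a simple abelian threefold, on which $X$ becomes a constant vector field.
\end{itemize}}

\vspace{0.2cm}

Nothing is assumed about the degree of $X$, its singular points, or the growth of its solutions. The hypothesis on $\MM$ holds if $\MM$ has positive Lebesgue measure, or merely Hausdorff dimension greater than~$4$. It implies that all solutions are meromorphic (Proposition~\ref{zeroone}).

Meromorphic solutions cannot be replaced by single-valued ones in Theorem~A. Ramanujan's vector field on $\C^3$, which is solved by the Eisenstein series $E_2,E_4,E_6$, has single-valued solutions with natural boundaries. It preserves no fibration, since the differential equation of the $j$-function is strongly minimal \cite{FS}.

Combined with the two-dimensional theory, Theorem~A shows that one variable can always be integrated by classical functions.

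\vspace{0.2cm}

\noindent {\bf Theorem B}. {\sl Under the assumptions of Theorem~A, one of the following holds:
\begin{itemize}
\item[(1)] There are a non-constant rational function $u$ on $M$ and constants $a,b\in\C$ such that $X(u)=au+b$.
\item[(2)] There is a dominant rational map from $M$ to an abelian variety of positive dimension that sends $X$ to a constant vector field.
\end{itemize}
In particular, item~(1) holds for every rational vector field on $\C^3$ with meromorphic solutions.}

\vspace{0.2cm}

In item~(1) we can normalize $u$ so that $X(u)$ equals $0$, $1$, or $au$. Along the solutions, $u$ is then a constant, the time $t$, or the exponential $e^{at}$, up to a constant of integration. Thus an autonomous system of order three on $\C^3$ with meromorphic solutions is either a family of autonomous systems of order two, or a system of order two whose coefficients depend algebraically on $t$ or on $e^{at}$. The Euler top illustrates the first case. The Painlev\'e equations P-I, P-II, P-IV have $X(u)=1$, and the modified equations P-III and P-V have $X(u)=u$.

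Recall next that a polynomial vector field is \emph{complete} if all its solutions are entire.

\vspace{0.2cm}

\noindent {\bf Theorem C}. {\sl Every complete polynomial vector field $X$ on $\C^3$ admits a non-constant polynomial $u$ such that $X(u)=au+b$ for some $a,b\in\C$. In particular, the flow of $X$ permutes the level surfaces of $u$.}

\vspace{0.2cm}

On $\C^2$, the analogous statement is contained in Brunella's classification \cite{Br1}; see \cite{KKL} for other affine surfaces. Theorems~B and~C are structure theorems rather than lists of normal forms. We do not study here the systems of order two to which they lead.

In dimension three, earlier classifications deal with special families, such as Chazy's equations \cite{Ch,G1} and quadratic homogeneous systems \cite{G2}. The closest general result, and the starting point of this work, is due to Rebelo and Reis \cite{RR}. Assuming that $\MM$ has Hausdorff dimension greater than $2n-2$, they prove that the foliation induced on every invariant surface has a Liouvillian first integral. On a threefold, this describes $X$ along its divisor of poles. They present it as a step towards a three-dimensional version of \cite{Br1,GR,G3} and towards the classification of complete polynomial vector fields on $\C^3$. The remaining difficulty is to pass from the divisor of poles to the whole threefold.

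\vspace{0.2cm}

\noindent {\bf Outline of the paper}. As in \cite{RR}, we begin with the resolution theorem of McQuillan--Panazzolo. Together with the foliated minimal model program, it provides a nef effective divisor $L$ that records the poles of $X$ which cannot be removed by a change of model (Section~\ref{sec:models}). If $L=0$, then $X$ is holomorphic on some model. Otherwise, our aim is to show that $L$, or an adjoint divisor attached to it, moves in a linear system.

Section~\ref{sec:growth} explains why this suffices. The growth of the solutions defines a degree on divisors for which $L$ has degree zero and the canonical divisor has non-positive degree. The first fact is a version of McQuillan's tautological inequality \cite{McQ1}, and the second is a Jacobian estimate in the manner of Carlson--Griffiths \cite{CG}. A pencil of degree zero yields a rational function that grows slowly along the solutions, and such functions form a field preserved by $X$.

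In Section~\ref{sec:surfaces} we prove that $L$ is semiample on each of its components. This relies on the classification of foliations on surfaces and on a rescaling argument of the kind used by Painlev\'e and in \cite{GR}. In Section~\ref{sec:moving} we extend sections from these components to the threefold. The abundance theorem does not apply directly, because the canonical divisor is in general far from pseudoeffective. We adapt instead the arguments by which Kawamata \cite{Ka} and Miyaoka \cite{Mi} proved abundance in numerical dimensions two and one; see also \cite{Ko}. The theorems are deduced in Section~\ref{sec:proofs}.

\vspace{0.2cm}

\noindent {\bf Background on minimal models}. We follow the terminology of \cite{KM}, and $\kappa$ denotes the Iitaka dimension. The following facts about projective pairs $(V,\Delta)$ of dimension at most three are used freely \cite{KM,Ko,KMM}.
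\begin{itemize}
\item For a $\Q$-factorial dlt pair, the minimal model program exists and terminates. Every negative extremal ray contains a rational curve $C$ with $-(K_V+\Delta)\cdot C\le 6$, and its locus is covered by rational curves in the ray. A Cartier divisor that is trivial on the ray descends through the contraction.
\item (Log abundance.) If the pair is log canonical and $K_V+\Delta$ is nef, then $K_V+\Delta$ is semiample. Hence, for a klt pair with $K_V+\Delta$ pseudoeffective, $\kappa(K_V+\Delta)$ equals the numerical dimension.
\end{itemize}

\section{Vector fields, meromorphic solutions, and polar divisors}\label{sec:models}

Let $X$ be a non-zero rational vector field on a projective manifold $M$ of dimension $n$, and let $\fol$ be the associated foliation. A \emph{model} is a normal projective variety birational to $M$. The transforms of $X$ and $\fol$ on a model keep the same names.

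A \emph{flow box} is a map $\Phi(t,s)$ obtained by flowing for time $|t|<\varepsilon$ a transversal made of regular points and parameterized by the unit polydisc $\BB\subset\C^{n-1}$. We always take it small enough to be an embedding whose image is relatively compact in an affine chart.

The next proposition is a Hartogs-type statement in the spirit of \cite{Sh}.

\begin{prop}\label{zeroone}
If $\MM$ is not pluripolar, then every regular point lies in $\MM$, and every flow box extends to a meromorphic map $\Phi:\C\times\BB\dashrightarrow M$.
\end{prop}

\begin{proof}
Countably many flow boxes cover the regular points. In one of them, the set $E\subset\BB$ of parameters of meromorphic solutions is therefore not pluripolar. Let $g$ be an affine coordinate. After rescaling $t$ and $g$, we have $g\circ\Phi=\sum a_k(s)t^k$ with $|a_k|\le1$. Put
$$
v_j(s)=\limsup_{k\to\infty}\frac1{jk}\log\big|\det\big(a_{k+i+l}(s)\big)_{0\le i,l<j}\big|\le0 .
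$$
Let $R_i(s)$ be the radius of the largest disc on which the series extends meromorphically with at most $i$ poles. Hadamard's formula \cite{Ha} gives $v_j=-\frac1j\sum_{i<j}\log R_i$. Thus $v_j$ decreases with $j$, and $v_j(s)\to-\infty$ exactly when the series is meromorphic on $\C$.

The upper regularization $v_j^*$ is plurisubharmonic or identically $-\infty$, and it equals $v_j$ outside a pluripolar set \cite{BT}. The decreasing limit of the $v_j^*$ is $-\infty$ on a non-pluripolar set, hence everywhere. So all solutions in the flow box are meromorphic. The same now holds for every flow box that meets the interior of $\MM$, and the set of regular points is connected. This proves the first assertion.

The second one is Rothstein's theorem \cite{Ro}: a holomorphic function on $\{|t|<\varepsilon\}\times\BB$ that extends meromorphically to $\C$ for each fixed $s$ extends meromorphically to $\C\times\BB$.
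\end{proof}

When the conclusion of Proposition~\ref{zeroone} holds, we say that $X$ \emph{has meromorphic solutions}. This property is birationally invariant. The following lemma is classical; compare \cite{GR,RR}.

\begin{lemma}\label{crossing}
Assume that $X$ has meromorphic solutions, and let $E$ be a prime divisor on a smooth model. If $X$ has a pole along $E$, then $E$ is invariant by $\fol$. If a solution not contained in $E$ passes through a general point of $E$, then $X$ has neither a zero nor a pole along $E$.
\end{lemma}

\begin{proof}
Near a general point of $E=\{x=0\}$ we have $X=x^jY$, with $Y$ holomorphic and non-vanishing. If $E$ is invariant, then the local leaves that meet $E$ lie in $E$. Otherwise $x$ is a coordinate on the leaves, and $x'=x^j\cdot(\text{unit})$. For $j<0$ the solutions reach $E$ and ramify there. For $j>0$ they do not reach $E$.
\end{proof}

Theorem~A will be an easy consequence of the following result.

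\begin{theorem}\label{main}
Let $X$ be a rational vector field with meromorphic solutions on a projective threefold. If $X$ preserves no fibration, then $X$ is holomorphic on some model.
\end{theorem}

\emph{From now until the end of Section~\ref{sec:moving}, we assume that $X$ is a counterexample to Theorem~\ref{main}.}

On each model, we represent the canonical class $K_\fol$ by the divisor of poles of $X$ minus its divisor of zeros. Recall that $\fol$ has \emph{canonical singularities} on a model if $K_\fol$ is $\Q$-Cartier there and, on every higher model, the divisor $K_\fol$ is at least the pull-back of the original one. We need three known facts.
\begin{itemize}
\item[(F1)] There is a model $M_0$ with quotient singularities on which $\fol$ has canonical singularities. In a uniformizing chart, a generator of $\fol$ has non-nilpotent linear part at each of its zeros \cite{MP}; see also \cite{CS}.
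\item[(F2)] If $K_\fol$ is not pseudoeffective on $M_0$, then the general leaf is a rational curve \cite{BM,CP}.
\item[(F3)] If $K_\fol$ is pseudoeffective on $M_0$, then there is a $\Q$-factorial model $M'$ on which $\fol$ has canonical singularities and $K_\fol$ is nef. On a common resolution, the pull-backs $N_0$ and $N$ of $K_\fol$ from $M_0$ and from $M'$ satisfy $N\le N_0$ \cite{McQ3}, \cite[Theorem~1.2]{CS}.
\end{itemize}

Since $X$ has no rational first integral, (F3) applies. We replace $M$ by a smooth model that dominates $M_0$ and $M'$ and on which
$$
N=L-L^-,\qquad N_0=L_0-L_0^- ,
$$
where each right-hand side is a difference of effective $\Q$-divisors with disjoint supports. To obtain it, principalize on $M_0$ and on $M'$ the ideal generated by a common Cartier multiple of the divisors of zeros and of poles. We may also assume that $D=\Supp L$ has simple normal crossings.

\begin{lemma}\label{nefL}
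The divisor $L$ is nef and non-zero, and $L\le L_0$.
\end{lemma}

\begin{proof}
The inequality follows from $N\le N_0$. Curves outside $D$ have non-negative intersection with $L$, and $L=N$ near $D$. Hence $L$ is nef. If $L=0$, then the nef divisor $N=-L^-$ is zero, and $X$ is holomorphic on $M'$. This was excluded.
\end{proof}

\section{Growth of solutions and divisors of degree zero}\label{sec:growth}

All the value distribution theory that we need is contained in the next proposition.

\begin{prop}\label{degree}
There is a linear form $h$ on the numerical classes of divisors of $M$, non-negative on effective divisors, with the following properties:
\begin{itemize}
\item[(a)] If $h(A)\le0$, then $h^0(M,A)\le1$.
\item[(b)] $h(K_M)\le0$.
\item[(c)] If $R$ is an effective divisor with $h(R)=0$ and $\tau\in H^0(M,\mathrm{Sym}^j\Omega^1_M(R))$, then the function $\tau(X,\dots,X)$ is constant.
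\item[(d)] $h(L)=0$.
\end{itemize}
\end{prop}

Fix a flow box disjoint from $\Supp L_0$, and let $\Phi:\C\times\BB\dashrightarrow M$ be its extension. For $r\ge2$, denote by $\langle w\rangle$ the mean of a function $w$ over the torus
$$
|t|=r,\qquad |s_1|=|s_2|=1-1/r .
$$
Let $A$ be a line bundle on $M$ with a smooth Hermitian metric. The bundle $\Phi^*A$ extends across the indeterminacy set of $\Phi$ and has a trivialization $e$. Put $T_A(r)=\langle-\log\|e\|\rangle$. Up to bounded functions, $T_A$ is additive in $A$ and depends only on its numerical class. For a non-zero holomorphic section $\sigma$ of $\Phi^*A$, we have
\begin{equation}\label{fmt}
T_A=\langle-\log\|\sigma\|\rangle+\langle\log|\sigma/e|\rangle .
\end{equation}
The last term is non-decreasing in $r$, and it is constant if $\sigma$ has no zeros. In particular, $T_A$ is bounded below when $A$ is effective.

Let $T=T_H$ for a very ample $H$ with the Fubini--Study metric. Then $T_A=O(T)$ for every $A$. We claim that $T(r)/\log r\to\infty$. Indeed, the corresponding mean over $|t|=r$, $|s_i|=1/2$ is convex in $\log r$ and bounded by $T$. If it were $O(\log r)$, then the solution would have finite area for almost every $s$ in the torus $|s_i|=1/2$. The algebraic leaves would thus fill a non-pluripolar set. Since they lie in countably many algebraic families, one of these families would cover $M$, and $X$ would have a rational first integral.

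For a meromorphic function $G$ on $\C\times\BB$, put $m(G)=\langle\log^+|G|\rangle$ and let $T(G)$ be its Nevanlinna characteristic. If $g$ is a quotient of two sections of $A$, then $T(g\circ\Phi)\le T_A+O(1)$.

By Borel's lemma, there is a sequence $r_j\to\infty$ with $T(r_j+1/T(r_j))\le2T(r_j)$. From now on, all estimates are taken along this sequence. We use the lemma on the logarithmic derivative in polydiscs \cite{St}, which results from averaging the classical estimate over coordinate discs. It bounds $m(\partial_iG/G)$ on a torus, up to a constant factor, by the logarithms of three quantities: the characteristic of $G$ on a larger torus, the radii, and the inverses of the gaps between the radii. Applying it finitely many times between $r_j$ and $r_j+1/T(r_j)$, we obtain
\begin{equation}\label{lld}
m(\partial^\beta G/G)=O(\log T+\log r)=o(T)
\end{equation}
for $G=g\circ\Phi$, for every $g\in\C(M)^*$, and for every multi-index $\beta$ in the variables $t,s_1,s_2$. After passing to a subsequence, we can define
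$$
h(A)=\lim_{j\to\infty}T_A(r_j)/T(r_j).
$$

\begin{proof}[Proof of items (a), (b), and (c)]
Call $g\in\C(M)$ \emph{small} if $T(g\circ\Phi)=o(T)$. The small functions form a field. It is preserved by $X$, because $X(g)\circ\Phi=\partial_tG$ and $T(\partial_tG)\le2T(G)+o(T)$ by \eqref{lld}. A function that is algebraic over this field is small, and the affine coordinates given by $H$ are not all small. Hence the field has transcendence degree at most~$2$. Since $X$ preserves no fibration, \emph{every small function is constant}. This proves (a).

Cover $M$ by finitely many charts whose coordinates are bounded rational functions. Then \eqref{lld} gives $\langle\log^+\|d\Phi\|\rangle=o(T)$. The Jacobian of $\Phi$ is a non-zero holomorphic section of $\Phi^*(-K_M)$ whose norm is $O(\|d\Phi\|^3)$. By \eqref{fmt}, $T_{-K_M}\ge-o(T)$, which is (b).

In (c), let $\sigma_R$ be the canonical section of $R$. The function $\tau(X,\dots,X)\circ\Phi$ is the value of $\Phi^*\tau$ on $\partial_t$. Its poles are bounded by $\Phi^*R$, and its modulus is $O(\|d\Phi\|^j/\|\sigma_R\circ\Phi\|)$. Its characteristic is therefore at most $T_R+o(T)$, so it is small.
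\end{proof}

\begin{proof}[Proof of item (d)]
It suffices to prove that $h(L_0)=0$. Choose $d$ such that $dK_\fol$ is Cartier on $M_0$, and let $\sigma$ be the pull-back by $\Phi$ of the canonical section of $dL_0$. We treat the two terms of \eqref{fmt} separately.

\vspace{0.1cm}
\noindent{\it Claim 1. The section $\sigma$ has no zeros.}

Let $\Sigma$ be a component of its zero set. It is not invariant by $\partial_t$, since it misses $\{0\}\times\BB$. As long as the Zariski closure of $\Phi(\Sigma)$ has codimension at least two, blow it up and resolve. Each such step lowers the order of the Jacobian of $\Phi$ along $\Sigma$. We thus reach a smooth model on which $\Phi(\Sigma)$ is Zariski-dense in a prime divisor $E$.

By Lemma~\ref{crossing}, the coefficient of $E$ in $K_\fol$ is zero. On the other hand, $E$ lies over $\Supp L_0$, so its coefficient in the pull-back of $N_0$ is positive. This is impossible, as the singularities on $M_0$ are canonical.

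\vspace{0.1cm}
\noindent{\it Claim 2. We have $\langle-\log\|\sigma\|\rangle=o(T)$.}

Cover $M_0$ by finitely many compact sets, each contained both in the image of a uniformizing chart and in an affine open set on which $dK_\fol=-\dv f$ for a rational function $f$. Over such a set we have $-\log\|\sigma\|=\log^+|f\circ\Phi|+O(1)$, and $Y=f^{-1/d}X$ generates $\fol$ in the chart. Let $J$ bound the orders of the isotropy groups.

Let $k\ge1$, and let $p$ be a point of the chart with isotropy group $I$. We first find a function $g$, regular near the image of $p$ in $M_0$, such that \emph{the $J$-jet of $Y^{dk}g$ at $p$ is non-zero}. The group $I$ multiplies $Y$ by a character $\chi$ with $\chi^d=1$.
\begin{itemize}
\item If $Y(p)\ne0$, averaging gives a semi-invariant function $x$ with $Y(x)=1$ and $x(p)=0$. Take for $g$ a high-order approximation of the invariant function $x^{dk}$.
\item If $Y(p)=0$, then $Y$ is a derivation of the algebra of $J$-jets at $p$. By (F1), its semisimple part $Y_s$ has an eigenvector of order one with non-zero eigenvalue. Multiply the translates of this eigenvector under $\ker\chi$, and add the translates of the product under $I/\ker\chi$. The summands are non-zero and have distinct eigenvalues, all with the same non-zero $d$-th power. Their sum is an invariant jet that no power of $Y^d$ annihilates. Take for $g$ a regular function with this jet.
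\end{itemize}
By compactness, for each $k$ there are finitely many open sets covering our compact sets, and on each of them a bounded rational function $g$ such that the $J$-jet of $Y^{dk}g$ is bounded away from zero.

Fix three algebraically independent regular functions $g_1,g_2,g_3$ on the affine set. By the chain rule, the $J$-jet of a function in the uniformizing chart is bounded by a constant times its derivatives of order at most $J$ with respect to $g_1,g_2,g_3$. These are linear combinations of the derivatives of order at most $J$ with respect to $t,s_1,s_2$. The coefficients belong to the differential field generated by the $g_i\circ\Phi$, so they have characteristic $O(T)$. They do not depend on $k$.

Now put $F=f\circ\Phi$ and $G=g\circ\Phi$. The function
$$
(Y^{dk}g)\circ\Phi=(F^{-1/d}\partial_t)^{dk}G
$$
and each of its partial derivatives equal $F^{-k}G$ times a polynomial in the quotients $\partial^\beta F/F$ and $\partial^\beta G/G$. Combining the last three observations, we get
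$$
-k\log\|\sigma\|\le\log^+W+\log^+Q_k+O_k(1).
$$
Here $\langle\log^+W\rangle\le CT$ with $C$ independent of $k$, while $\langle\log^+Q_k\rangle=o(T)$ by \eqref{lld}. Since $k$ is arbitrary, Claim~2 follows, and so does (d).
\end{proof}

We extend $h$ as follows. Let $V$ be a normal projective threefold with a dominant rational map to $M$, and let $A$ be a $\Q$-Cartier divisor on $V$. Pull $A$ back to a resolution of the map and push it forward to $M$. The value of $h$ on the result is the \emph{degree} of $A$, again denoted by $h(A)$. Pseudoeffective divisors have non-negative degree. A pencil on $V$ pushes forward to infinitely many linearly equivalent divisors on $M$. Hence
\begin{equation}\label{rigid}
h(A)\le0\quad\Longrightarrow\quad h^0(V,A)\le1
\end{equation}
for every Cartier divisor $A$ on $V$. In particular, a sum of nef divisors of degree zero is never big, so that
\begin{equation}\label{triple}
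A_1\cdot A_2\cdot A_3=0\quad\text{whenever the $A_i$ are nef of degree zero.}
\end{equation}

We close this section with two consequences of Proposition~\ref{degree}.

\begin{lemma}\label{regular}
Let $V\to M$ be a generically finite morphism from a smooth projective threefold, with $\C(V)$ Galois over $\C(M)$. If every branch divisor in $M$ has degree zero, then $H^1(V,\OO_V)=0$. In particular, $H^1(M,\OO_M)=0$.
\end{lemma}

\begin{proof}
Let $\theta$ be a holomorphic $1$-form on $V$. The elementary symmetric functions of its conjugates are symmetric differentials on $M$ with poles on the branch divisors only. By Proposition~\ref{degree}(c), $\theta(X)$ is algebraic over $\C$, hence constant. The Albanese map of $V$ therefore sends $X$ to a constant vector field.

The function field of the Albanese image is preserved by $X$ and by the Galois group. Its intersection with $\C(M)$ has the same transcendence degree, which must then be $0$ or $3$. In the latter case $K_V$ is effective. For small $\varepsilon>0$, log abundance and Lemma~\ref{nefL} give $\kappa(K_V+\varepsilon L)\ge1$, where $L$ is pulled back to $V$. But $h(K_V)\le0$ by the ramification formula, and this contradicts \eqref{rigid}.
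\end{proof}

\begin{lemma}\label{nocurves}
No curve $C$ with $L\cdot C=0$ passes through a very general point of $M$.
\end{lemma}

\begin{proof}
First, $N\not\equiv0$. Otherwise, by Lemma~\ref{regular}, the disjoint divisors $L$ and $L^-$ would have linearly equivalent multiples, against \eqref{rigid}. Note also that $h(N)=0$, since $N$ is nef and $N\le L$.

Suppose that such curves $C$ exist. They satisfy $N\cdot C=0$. Let $\pi:M\dashrightarrow B$ be the nef reduction of $N$ \cite{Nef}. This is an almost holomorphic map such that $N$ is numerically trivial on the general fiber, and which contracts every $N$-trivial curve through a very general point. Here $\dim B$ is $1$ or $2$. If $\dim B=1$, the Hodge index theorem shows that $N$ is numerically a positive multiple of a fiber. The fibers then have degree zero, against \eqref{rigid}. So $\dim B=2$, and the general fiber $C$ satisfies $L\cdot C=0$.

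Let $E$ be an exceptional divisor of $M\to M'$, and suppose that $E\cdot C>0$. Then $E$ is generically finite over $B$, and it is covered by $N$-trivial curves $\gamma$. The fibers of $\pi$ meeting a very general $\gamma$ sweep out a surface on which $N$ is trivial along the fibers and along a multisection. By the Hodge index theorem, $N$ is numerically trivial on this surface. This contradicts the defining property of $\pi$.

Thus $C$ misses $\Supp L$ and the exceptional divisors, so $X$ is holomorphic near $C$. As $C$ is compact, $d\pi(X)$ is constant along $C$. Hence $X$ preserves the fibration $\pi$, a contradiction.
\end{proof}

\section{Adjoint divisors and invariant surfaces}\label{sec:surfaces}

In this section we construct a nef adjoint divisor $\Lambda$ of degree zero, and we show that it is semiample on each component of the polar divisor. Divisors on different models that have the same pull-back to a common resolution are denoted by the same letter.

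\begin{lemma}\label{mmp}
Let $V$ be a smooth model dominating $M$, let $\Delta$ be a reduced simple normal crossing divisor on $V$, and let $A$ be a $\Q$-divisor such that $A-L$ is nef. There is a sequence of steps of the $(K_V+\Delta)$-minimal model program, all trivial for $A$ and for $L$, after which $K+\Delta+mA$ is nef for all large $m$.
\end{lemma}

\begin{proof}
Take $m$ such that $mA$ is seven times a Cartier divisor. By the bound on the length of extremal rays, a ray that is negative for $K+\Delta+mA$ is $A$-trivial. It is also $L$-trivial, since $L$ and $A-L$ are nef. Both divisors descend, so the argument can be repeated until the program terminates. It cannot end with a Mori fibration, by Lemma~\ref{nocurves}.
\end{proof}

Apply the lemma to $(M,D)$ with $A=L$. We obtain a $\Q$-factorial dlt pair $(M_1,D_1)$ with $D_1=\Supp L$. Fix $m$ so large that both
$$
\Lambda=K_{M_1}+D_1+mL
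$$
and $\Lambda-L$ are nef. On a common resolution, $K_M+D+mL$ is the sum of $\Lambda$ and an effective divisor whose support contains every divisor contracted by $M\dashrightarrow M_1$. By Proposition~\ref{degree}, we have $h(K_M+D+mL)\le0$. Therefore \emph{$\Lambda$ and all the contracted divisors of $M$ have degree zero}. Since $L$ is effective, \eqref{triple} gives
\begin{equation}\label{onS}
L^2\cdot S=\Lambda\cdot L\cdot S=0\qquad\text{for each component $S$ of $D_1$.}
\end{equation}

\begin{prop}\label{Lambda}
The divisor $\Lambda$ is semiample on every component of $D_1$.
\end{prop}

This will follow from a statement on the foliated minimal model $M'$.

\begin{prop}\label{polar}
Let $S$ be a component of the divisor of poles of $X$ on $M'$. Then $K_\fol$ is semiample on the normalization $S^\nu$ of $S$.
\end{prop}

\begin{proof}[Proof of Proposition~\ref{Lambda} from Proposition~\ref{polar}]
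Each component of $D$ maps into the divisor of poles on $M'$, and $L=N$ near it. A line bundle on a normal variety is semiample if its pull-back by a proper surjective morphism is. Hence $L$ is semiample on each component $S_1$ of $D_1$. By adjunction, $\Lambda|_{S_1}$ is then $\Q$-linearly equivalent to the log canonical divisor of a log canonical surface pair. It is nef, so it is semiample.
\end{proof}

The rest of the section is devoted to Proposition~\ref{polar}. By Lemma~\ref{crossing}, $S$ is invariant. Choose a smooth model dominating $M$ on which the following two conditions hold:
\begin{itemize}
\item the transform $\widetilde S$ of $S$, the exceptional divisors over $M'$, and $\dv X$ have simple normal crossings;
\item the foliation $\gol$ induced on $\widetilde S$ is reduced in the sense of Seidenberg.
\end{itemize}
Put $N_S=N|_{\widetilde S}=L|_{\widetilde S}$. This nef divisor is a pull-back from $S^\nu$.

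\begin{lemma}\label{numerics}
We have $N_S^2=0$ and $N_S\cdot K_{\widetilde S}\le0$.
\end{lemma}

\begin{proof}
The equality follows from $L^3=0$. If $S$ gives a component of $D_1$, the inequality follows from \eqref{onS} and adjunction, since the different is effective. Otherwise, $S$ is contracted by an $L$-trivial step, so $\widetilde S$ is covered by $N_S$-trivial rational curves $R$. The Hodge index theorem gives $N_S\equiv cR$ with $c\ge0$, and $K_{\widetilde S}\cdot R<0$.
\end{proof}

Locally on $M'$, write $dK_\fol=-\dv f$ and $Y=f^{-1/d}X$, for a suitable $d$. The restriction of $Y$ to $\widetilde S$ is a multivalued multiple of a generator of $\gol$. The orders of this multiple define a $\Q$-divisor $\Delta$ with
$$
N_S\sim_\Q K_\gol+\Delta .
$$
The image of $\Delta$ on $S^\nu$ is effective \cite[Section~2]{CS}. Indeed, $Y$ is regular on the index-one cover of $K_\fol$, and vector fields lift to normalizations.

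The next lemma is where the single-valuedness of the solutions is used along $S$. For a prime divisor $\Gamma\subset\widetilde S$, let $\epsilon(\Gamma)$ be $0$ if $\Gamma$ is invariant by $\gol$, and $1$ otherwise.

\begin{lemma}\label{coefficients}
The coefficient of $\Gamma$ in $\Delta$ is at most $\epsilon(\Gamma)$.
\end{lemma}

\begin{proof}
At a general point of $\Gamma$, choose coordinates such that $\widetilde S=\{x=0\}$, $\Gamma=\{x=y=0\}$, and $N$ and $\dv X$ are supported in $\{xy=0\}$. Write $N=k\{x=0\}+l\{y=0\}$, where $k\ge1$ is an integer and $l\in\Q$. Then
$$
X=x^{-k}(a\,x\partial_x+b\,y\partial_y+c\,\partial_z),\qquad
Y=(\text{unit})\cdot y^l(a\,x\partial_x+b\,y\partial_y+c\,\partial_z),
$$
where $a,b,c$ have poles at most along $\{y=0\}$. Let $v$ denote the order along $\Gamma$ of the restriction to $\widetilde S$, and put $e=\min(v(b),v(c))<\infty$. The coefficient of $\Gamma$ in $\Delta$ is $l+e+\epsilon(\Gamma)$. We must show that $l+e\le0$.

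In the coordinates $(w,y,z)$ with $x=wy^j$, we have
$$
Y=(\text{unit})\cdot y^l\big((a-jb)\,w\partial_w+b\,y\partial_y+c\,\partial_z\big).
$$
If $l+\min(v(a),e)>0$, then for large $j$ this vector field vanishes along the exceptional divisor $\{y=0\}$. That is impossible, since the singularities on $M'$ are canonical. It thus suffices to prove that $v(a)\ge e$.

Suppose that $v(a)<e$. On $\widetilde S$, consider $Z=(b/a)\,y\partial_y+(c/a)\,\partial_z$. In the coordinates $(\log y,z)$, this vector field and its first derivatives are $O(y)$. Choose $p_0\in\widetilde S$ near our point of $\Gamma$, with $Z(p_0)\ne0$ and with $y_0=y(p_0)$ small and non-zero. For $|\tau|\le10$, the orbit $p(\tau)$ of $Z$ through $p_0$ satisfies, in these coordinates,
$$
p(\tau)-p_0=\tau Z(p_0)+O\big(|y_0\tau|\,\|Z(p_0)\|\big),\qquad a(p(\tau))/a(p_0)=1+O(y_0).
$$
In particular, $p(\tau)\ne p_0$ for $\tau\ne0$.

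Now follow the orbit of $x^kX/a$ through $(x_0,p_0)$, and let $x_0\to0$. After dividing the first coordinate by $x_0$, this orbit converges uniformly to $(e^\tau,p(\tau))$. The time $t(\tau)$ of $X$ along it satisfies $dt=x^k\,d\tau/a$. So, for $y_0$ small and $x_0$ much smaller, the function $a(p_0)x_0^{-k}t(\tau)$ is uniformly close to $(e^{k\tau}-1)/k$. By Rouch\'e's theorem, $t(\tau_1)=0$ for some $\tau_1$ near $2\pi i/k$. The points of the orbit at $0$ and at $\tau_1$ are distinct, but they are values of the same meromorphic solution at the same time. This is a contradiction.
\end{proof}

We now recall the classification of reduced foliations on surfaces, due to Miyaoka, McQuillan, and Brunella; see \cite{McQ2} and \cite[Chapters~7--9]{Br2}. If $K_\gol$ is not pseudoeffective, then $\gol$ is a rational fibration. Otherwise, let $K_\gol=\Pi+\Theta$ be the Zariski decomposition. The negative part $\Theta$ consists of invariant curves, which can be contracted to quotient singularities. If $\Pi^2=0$, then one of the following holds:
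\begin{itemize}
\item $\kappa(K_\gol)=1$;
\item $\Pi\sim_\Q0$;
\item $\gol$ is one of the two tautological foliations of an irreducible quotient of the bidisc.
\end{itemize}
In the last case $\Pi\cdot K_{\widetilde S}>0$. Indeed, the canonical divisor of the minimal compactification of the quotient is the sum of the classes $\Pi$ and $\Pi'$ of the two foliations, and $\Pi\cdot\Pi'>0$.

\begin{proof}[Proof of Proposition~\ref{polar}]
Write $\Delta=\Delta^+-\Delta^-$ as a difference of effective divisors with no common component. Then $\Delta^-$ is exceptional over $S^\nu$. By Lemma~\ref{coefficients}, the components of $\Delta^+$ are not invariant and have coefficients at most~$1$. The divisor
$$
A=K_\gol+\Delta^+\sim_\Q N_S+\Delta^-
$$
has positive part $N_S$, and $\kappa(A)=\kappa(N_S)$. On a surface, a nef divisor of square zero with $\kappa\ge1$ is semiample. So we are done whenever $\kappa(A)\ge1$.

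Suppose first that $\gol$ is a rational fibration. After a finite base change, $\Delta^+$ meets the generic fiber at rational points $x_i$, with weights $b_i\le1$. Since $A$ is pseudoeffective, $\sum b_i\ge2$. Consider the forms
$$
\eta_{ij}=d\log\frac{x-x_i}{x-x_j}
$$
along the fibers. Evaluated on a generator of $\gol$, they have no poles along vertical divisors, since those are invariant.

Every rational vector $(b_i')$ with $0\le b_i'\le b_i$ and $\sum b_i'=2$ is a convex combination of vectors having two entries $1$ and all other entries $0$. The corresponding product of the $\eta_{ij}$ is a section of a multiple of the pull-back of $A$. Its zeros on the generic fiber are given by the differences $b_i-b_i'$. If $\sum b_i>2$, different choices of $(b_i')$ show that $\kappa(A)\ge1$. If $\sum b_i=2$, we get $\kappa(N_S)\ge0$, and $N_S$ has degree zero on the fibers. By Zariski's lemma, $N_S$ is then $\Q$-linearly equivalent to a non-negative combination of fibers, so it is semiample.

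Suppose next that $K_\gol$ is pseudoeffective. Then $N_S-\Pi$ is pseudoeffective, and therefore $\Pi^2=\Pi\cdot N_S=0$. If $\kappa(K_\gol)=1$, we are done. In the bidisc case, $N_S$ would be numerically a positive multiple of $\Pi$, against Lemma~\ref{numerics}.

There remains the case $\Pi\sim_\Q0$. If $\Delta^+=0$, then $N_S\sim_\Q0$. Otherwise, let $\Gamma$ be a component of $\Delta^+$. Contract $\Theta$ and pass to the cyclic cover that trivializes $K_\gol$. There the foliation is generated by a global vector field, whose flow moves each curve above $\Gamma$. Such a curve is nef. Either it has positive square, or its translates are disjoint and are fibers of a fibration. In both cases it has $\kappa\ge1$. Hence $\kappa(\Theta+\Gamma)\ge1$, and so $\kappa(A)\ge1$.
\end{proof}

\section{Moving the polar divisor}\label{sec:moving}

We now prove Theorem~\ref{main} by showing that both $\Lambda^2\not\equiv0$ and $\Lambda^2\equiv0$ contradict \eqref{rigid}.

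\begin{prop}\label{nutwo}
The case $\Lambda^2\not\equiv0$ does not occur.
\end{prop}

\begin{proof}
Apply Lemma~\ref{mmp} to a smooth model dominating $M$ and $M_1$, with $\Delta=0$ and $A=\Lambda$. We obtain a terminal model on which $K+m\Lambda$ is nef for large $m$. This divisor has degree zero, because the pull-back of $K$ can only decrease along the program. Terminal threefold singularities are isolated. Let $W$ be a resolution that is an isomorphism over the smooth locus, and write $K=K_W$. The divisor $\Lambda$ is trivial on the exceptional divisors, so \eqref{triple} gives
$$
\Lambda^3=K\cdot\Lambda^2=K^2\cdot\Lambda=\Lambda^2\cdot L=0 .
$$
We replace $\Lambda$ by a Cartier multiple, and we let $H$ be an ample divisor on $W$.

By the Hodge index theorem, the form $(A,A')\mapsto\Lambda\cdot A\cdot A'$ is negative semidefinite on the hyperplane $\{A:\Lambda^2\cdot A=0\}$. The class $K$ is isotropic, so it is orthogonal to this hyperplane. For $A$ in the hyperplane, Riemann--Roch therefore reads
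\begin{equation}\label{rr}
\chi(m\Lambda+A)=m\Big(\frac{\Lambda\cdot A^2}2+\frac{\Lambda\cdot c_2(W)}{12}\Big)+O(1).
\end{equation}

Moreover, $h^2(m\Lambda+A)$ is bounded for $m\ge0$. To see this, take $H$ smooth and sufficiently ample. Fujita's vanishing theorem identifies this group with $H^1(H,m\Lambda+A+H)$. The latter has bounded dimension, because $\Lambda|_H$ is nef and big. Taking $A=0$ in \eqref{rr} and using \eqref{rigid}, we find
\begin{equation}\label{ctwo}
\Lambda\cdot c_2(W)\le0 .
\end{equation}

Since $\Lambda|_H$ is big and $L$ is nef and non-zero, we have $\Lambda\cdot L\cdot H>0$. Choose a component $S$ of $\Supp L$ on $W$ with $\Lambda|_S\not\equiv0$. Then $\Lambda^2\cdot S=0$. The center of $S$ on $M_1$ lies in $D_1$, so $\Lambda$ is semiample on the normalization of $S$ by Proposition~\ref{Lambda}. Let $\Sigma$ be the singular subscheme of $S$ and $[\Sigma]$ its one-dimensional cycle.

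\vspace{0.1cm}
\noindent{\it Claim. We have $\Lambda\cdot c_2(W)=\Lambda\cdot S^2=\Lambda\cdot[\Sigma]=0$.}

We measure slopes against the class $\Lambda^2$. The tangent sheaf $\mathcal T_W$ has no subsheaf of positive slope. Otherwise its maximal destabilizing subsheaf would be a foliation $\mathcal H$ with $K_{\mathcal H}\cdot\Lambda^2<0$ \cite{CP}. Since $\Lambda^3=0$, bend and break \cite[Corollary~2.28]{Sp} would then give a $\Lambda$-trivial rational curve through a general point. Such a curve is $L$-trivial, against Lemma~\ref{nocurves}.

Let $\mathcal E$ be the kernel of $\mathcal T_W\to\OO_S(S)$. It has slope zero, so it is semistable. The cokernel of this map is $\OO_\Sigma(S)$, and hence
$$
c_1(\mathcal E)=-K-S,\qquad \ch_2(\mathcal E)=\tfrac12K^2-c_2(W)-\tfrac12S^2+[\Sigma].
$$
The Jordan--H\"older factors $\mathcal E_i$ of $\mathcal E$, of ranks $r_i$, remain stable for the polarization $\Lambda+\varepsilon H$ when $\varepsilon$ is small. Bogomolov's inequality gives, in the limit,
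$$
\Lambda\cdot\ch_2(\mathcal E_i)\le\Lambda\cdot c_1(\mathcal E_i)^2/2r_i .
$$
The classes $c_1(\mathcal E_i)$ lie in the hyperplane above. Summing and applying the Cauchy--Schwarz inequality, we obtain $\Lambda\cdot\ch_2(\mathcal E)\le\Lambda\cdot c_1(\mathcal E)^2/6$. This means that
$$
-\Lambda\cdot c_2(W)-\tfrac23\,\Lambda\cdot S^2+\Lambda\cdot[\Sigma]\le0 .
$$
Each of the three terms is non-negative, the first one by \eqref{ctwo}. The claim follows.

\vspace{0.1cm}

By the claim and \eqref{rr}, $\chi(m\Lambda-S)$ is bounded. So are $h^0(m\Lambda-S)$ and $h^2(m\Lambda-S)$, and therefore so is $h^1(m\Lambda-S)$. It follows that
$$
h^0(S,m\Lambda)\le h^0(W,m\Lambda)+h^1(W,m\Lambda-S)=O(1).
$$
However, on the normalization of $S$, the number of sections of $m\Lambda$ is unbounded. The quotient of the two structure sheaves is supported on $\Sigma$, where $\Lambda$ is numerically trivial. The condition that a section descends to $S$ thus has bounded codimension. Hence $h^0(S,m\Lambda)$ is unbounded, a contradiction.
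\end{proof}

\begin{prop}\label{nuone}
The case $\Lambda^2\equiv0$ does not occur.
\end{prop}

\begin{proof}
Since $L$ and $\Lambda-L$ are nef, we have $\Lambda\cdot L\equiv L^2\equiv0$. By the Hodge index theorem, $\Lambda$ and $L$ are numerically proportional. By Lemma~\ref{regular},
$$
K_{M_1}+D_1\sim_\Q\lambda L
$$
for some $\lambda\in\Q$. If $\lambda>0$, log abundance shows that $L$ is semiample, against \eqref{rigid}. We can thus assume that $\lambda\le0$.

\vspace{0.1cm}
\noindent{\it Step 1: a global cover.}
There is a rational pluricanonical form on $M_1$ whose divisor is a multiple of $\lambda L-D_1$. Let $V\to M_1$ be the normal cyclic cover obtained by extracting a root of this form. In codimension one, it ramifies only over $D_1$. Let $D_V$ be the reduced preimage of $D_1$, and denote the pull-back of $L$ again by $L$. The pair $(V,D_V)$ is log canonical, and $V$ has rational singularities. There is a rational $3$-form on $V$ with divisor $-P$, where
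$$
P=D_V-\lambda L\ge D_V .
$$

The branch divisors of this cover in $M$ are components of $D$ or divisors contracted on $M_1$. All of them have degree zero, so $H^1(V,\OO_V)=0$ by Lemma~\ref{regular}. By duality, $H^2(V,\omega_V)=0$. The exact sequence
$$
0\to\omega_V\to\OO_V\to\OO_P\to0
$$
then gives $H^1(P,\OO_P)=0$. Consequently, numerically trivial line bundles on the scheme $P$ are torsion. Since $L^2\equiv0$, this applies to $L$. After replacing $L$ by a multiple and adjusting $\lambda$, we may assume that \emph{$L$ is Cartier and $\OO_P(L)$ is trivial}.

\vspace{0.1cm}
\noindent{\it Step 2: a local cover.}
Let $D^\circ$ be a connected component of $D_V$, and let $U$ be a small open neighborhood that retracts onto it. Let $e$ be a common multiple of the coefficients $a_i$ of $L$. The Chern class of $L$ vanishes on $U$, so $\OO_U(L)$ has an $e$-th root. Its restriction to $D^\circ$ is $e$-torsion, and therefore comes from $H^1(D^\circ,\Z/e)=H^1(U,\Z/e)$. After a twist, this restriction is trivial.

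Extract an $e$-th root of the canonical section of $L$, normalize, and take a connected component. We obtain a finite map $\rho:U'\to U$, ramified only over $D^\circ$, with ramification indices $e/a_i$. We have $\rho^*L=eE$, where $E$ is a reduced Cartier divisor and $\OO_E(E)$ is trivial. We may assume that $E$ is connected. The pull-back of our $3$-form has divisor $(\mu-1)E$, where $\mu=\lambda e$ is a non-positive integer.

The space $U'$ is Cohen--Macaulay and the pair $(U',E)$ is log canonical. Hence the projective surface $E$ has Du Bois singularities \cite{KK}, and the maps $H^i(E,\C)\to H^i(E,\OO_E)$ are onto. Denote by $E_k$ the subscheme $kE$. These maps factor through $H^i(\OO_{E_k})$, and so
\begin{equation}\label{dubois}
H^i(\OO_{E_k})\to H^i(\OO_E)\quad\text{is onto for all $i$ and $k$.}
\end{equation}
By adjunction, the dualizing sheaf of $E_k$ is $\OO_{E_k}((\mu+k-1)E)$. In particular, $h^0(\OO_E)=h^2(\OO_E)=1$.

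\vspace{0.1cm}
\noindent{\it Step 3: $\OO(E)$ is trivial on every $E_n$.}
We argue by induction and suppose that this holds for some $n\ge1$. For $2\le k\le n+1$, we then have exact sequences
$$
0\to\OO_{E_{k-1}}\to\OO_{E_k}\to\OO_E\to0 .
$$
By \eqref{dubois}, they give $h^0(\OO_{E_k})=h^2(\OO_{E_k})=k$. In particular, $H^0(\OO_{E_{n+1}})\to H^0(\OO_{E_n})$ is onto. The kernel of $\Pic(E_{n+1})\to\Pic(E_n)$ is therefore the vector space $H^1(\OO_E)$, which has no torsion. It thus suffices to show that $\OO(E)$ is torsion on $E_{n+1}$.

By duality, $\OO((\mu+n)E)$ has $n+1$ independent sections on $E_{n+1}$. Those that vanish on $E$ are sections of a trivial bundle on $E_n$, so they span a space of dimension $n$. Some section is thus non-zero on $E$, and it vanishes nowhere. Hence $\OO((\mu+n)E)$ is trivial on $E_{n+1}$. This settles the case $\mu+n\ne0$.

Suppose that $\mu+n=0$. The pull-back of a function in the ideal of $P$ vanishes along each component of $E$ to order at least
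$$
(e/a_i)(1-\lambda a_i)\ge1-\mu=n+1 .
$$
So $\rho$ maps the scheme $E_{n+1}$ into $P$. By Step~1, $\OO(eE)=\rho^*\OO(L)$ is trivial on $E_{n+1}$. The induction is complete.

\vspace{0.1cm}
\noindent{\it Step 4: conclusion.}
Let $\delta=\deg\rho$, and take $n\ge\delta e$. A trivialization of $\rho^*\OO(L)$ on $E_n$ lifts locally to generators whose ratios are congruent to $1$ modulo $\OO(-nE)$. Their norms are local generators of $\OO(\delta L)$ whose ratios are congruent to $1$ modulo $\OO(-\delta L)$. Hence $H^0(\OO_{\delta L}(\delta L))\ne0$. Since $H^1(V,\OO_V)=0$, we conclude that $h^0(V,\delta L)\ge2$. This contradicts \eqref{rigid}.
\end{proof}

Propositions~\ref{nutwo} and~\ref{nuone} complete the proof of Theorem~\ref{main}.

\section{Proofs for Theorems~A, B, and~C}\label{sec:proofs}

We begin with a standard remark on holomorphic vector fields.

\begin{lemma}\label{holomorphic}
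Let $X$ be a holomorphic vector field on a normal projective variety of dimension at least two. If $X$ preserves no fibration, then it is birationally a constant vector field on a simple abelian variety.
\end{lemma}

\begin{proof}
The Zariski closure of the flow is a connected commutative algebraic group $G$. As there is no rational first integral, $G$ has a dense orbit, by Rosenlicht's theorem. This orbit is isomorphic to $G$, and $X$ is translation-invariant on it. The quotient by a proper closed subgroup of positive dimension would be a preserved fibration. So there is no such subgroup, and $G$ is a simple abelian variety.
\end{proof}

\begin{proof}[Proof of Theorem~A]
Combine Proposition~\ref{zeroone}, Theorem~\ref{main}, and Lemma~\ref{holomorphic}.
\end{proof}

\begin{proof}[Proof of Theorem~B]
Among the subfields of $\C(M)$ preserved by $X$, choose one of minimal positive transcendence degree. It is the function field of a projective manifold $B$ carrying a vector field $X_B$ that preserves no fibration. If $X_B=0$, then item~(1) holds. Otherwise $X_B$ has meromorphic solutions, namely the images of those of $X$.

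If $B$ is a curve, then $X_B$ has no poles, by Lemma~\ref{crossing}. So $B$ is rational or elliptic, which gives item~(1) or item~(2). If $B$ is a surface, we use \cite[Theorem~B]{GR}: up to a birational transformation, a meromorphic vector field with single-valued solutions on a projective surface is holomorphic, has a first integral, or preserves a fibration. Item~(2) then follows from Lemma~\ref{holomorphic}. If $\dim B=3$, it follows from Theorem~A.

Finally, a rational variety admits no non-constant rational map to an abelian variety.
\end{proof}

\begin{proof}[Proof of Theorem~C]
We may assume that $X\ne0$. By Theorem~B, there is a non-constant rational function $v$ with $X(v)=av+b$. If $v$ is not a polynomial, then its denominator $q$ satisfies $X(q)=cq$ for some polynomial $c$. If $c$ is constant, take $u=q$. If $c$ is a non-constant first integral, take $u=c$. We now assume that $X(c)\ne0$.

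Let $\mathbb K$ be the algebraic closure in $\C(x,y,z)$ of the field generated by $c$, $X(c)$, $X^2(c),\dots$ We claim that $q\notin\mathbb K$. Along a general solution, $q$ is a non-constant entire function without zeros, and $c$ is its logarithmic derivative. Outside a set of radii of finite measure, $c$ and its derivatives therefore have characteristic $O(\log T(r,q)+\log r)$. If $q\in\mathbb K$, the same bound holds for $T(r,q)$. Then $q$ is a polynomial in $t$, which is absurd.

Thus $\mathbb K$ has transcendence degree $1$ or $2$. The ring $R=\mathbb K\cap\C[x,y,z]$ is normal, is preserved by $X$, and has fraction field $\mathbb K$. It is finitely generated by Zariski's theorem \cite{Za}. If the transcendence degree is~$1$, then $\operatorname{Spec}R$ is a normal affine curve dominated by $\C^3$, so $R=\C[u]$. In this case $X(u)$ is a polynomial in $u$, and completeness forces it to have degree at most one.

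Assume now that $\Sigma=\operatorname{Spec}R$ is a surface. It is unirational, and the general solution of $X$ on it is an entire map into $\Sigma$. The proof of Theorem~B, applied to $\Sigma$, shows that $X$ preserves a fibration $\pi:\Sigma\dashrightarrow\PP^1$, which we may take to have connected fibers. Compactify a resolution of $\Sigma$ by a curve $\partial$, in such a way that the resulting surface is smooth and $\pi$ is a morphism. If $\partial$ contains a whole fiber, then a suitable coordinate on $\PP^1$ is a polynomial on $\C^3$. It generates a field of transcendence degree~$1$ preserved by $X$, and the previous paragraph applies.

Otherwise, the vertical components of $\partial$ have negative definite intersection matrix. The space $R_k$ of elements of $R$ with poles of order at most $k$ along the horizontal components is then finite-dimensional. Let $E$ be a horizontal component. If $X$ had a pole along $E$, its leading part would be tangent to the fibers, and $E$ would not be invariant. This is excluded by Lemma~\ref{crossing}. Nor can $X$ be transverse to $E$, since general solutions do not leave $\Sigma$. Hence $X$ preserves $R_k$. For large $k$, an eigenvector of $X$ in $R_k/\C$ is the required polynomial $u$.
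\end{proof}

\section{Final comments}

Proposition~\ref{zeroone} holds in every dimension. The estimates of Section~\ref{sec:growth} also make no essential use of the dimension, once a model as in (F1) is available. Dimension three enters through (F1) and (F3), through the classification of foliations on the polar surfaces, and throughout Section~\ref{sec:moving}. It is natural to ask whether Theorem~B holds in all dimensions. A positive answer would mean that every algebraic differential system with meromorphic solutions has a first integral or a classical ``time function''.

In dimension two, Guillot \cite{G3} needs only one Zariski-dense single-valued solution. Our argument uses a non-pluripolar family of solutions, in particular to estimate the Jacobian in Proposition~\ref{degree}. We do not know whether a single Zariski-dense meromorphic solution suffices in Theorem~A.

\begin{thebibliography}{99}

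\bibitem{Nef} T. Bauer, F. Campana, T. Eckl, S. Kebekus, T. Peternell, S. Rams, T. Szemberg, L. Wotzlaw, \emph{A reduction map for nef line bundles}, in: Complex geometry (G\"ottingen, 2000), Springer, 2002, 27--36.

\bibitem{BT} E. Bedford, B. A. Taylor, \emph{A new capacity for plurisubharmonic functions}, Acta Math. 149 (1982), 1--40.

\bibitem{BM} F. Bogomolov, M. McQuillan, \emph{Rational curves on foliated varieties}, in: Foliation theory in algebraic geometry, Springer, 2016, 21--51.

\bibitem{Br1} M. Brunella, \emph{Complete polynomial vector fields on the complex plane}, Topology 43 (2004), 433--445.

\bibitem{Br2} M. Brunella, \emph{Birational geometry of foliations}, IMPA Monographs 1, Springer, 2015.

\bibitem{CP} F. Campana, M. P\u{a}un, \emph{Foliations with positive slopes and birational stability of orbifold cotangent bundles}, Publ. Math. IH\'ES 129 (2019), 1--49.

\bibitem{CG} J. Carlson, P. Griffiths, \emph{A defect relation for equidimensional holomorphic mappings between algebraic varieties}, Ann. of Math. 95 (1972), 557--584.

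\bibitem{CS} P. Cascini, C. Spicer, \emph{On the MMP for rank one foliations on threefolds}, arXiv:2012.11433.

\bibitem{Ch} J. Chazy, \emph{Sur les \'equations diff\'erentielles du troisi\`eme ordre et d'ordre sup\'erieur dont l'int\'egrale g\'en\'erale a ses points critiques fixes}, Acta Math. 34 (1911), 317--385.

\bibitem{FS} J. Freitag, T. Scanlon, \emph{Strong minimality and the $j$-function}, J. Eur. Math. Soc. 20 (2018), 119--136.

\bibitem{G1} A. Guillot, \emph{The geometry of Chazy's homogeneous third-order differential equations}, Funkcial. Ekvac. 55 (2012), 67--87.

\bibitem{G2} A. Guillot, \emph{Quadratic differential equations in three variables without multivalued solutions: Part I}, SIGMA 14 (2018), 122.

\bibitem{G3} A. Guillot, \emph{Meromorphic vector fields with single-valued solutions on complex surfaces}, Adv. Math. 354 (2019), 106742.

\bibitem{GR} A. Guillot, J. Rebelo, \emph{Semicomplete meromorphic vector fields on complex surfaces}, J. Reine Angew. Math. 667 (2012), 27--65.

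\bibitem{Ha} J. Hadamard, \emph{Essai sur l'\'etude des fonctions donn\'ees par leur d\'eveloppement de Taylor}, J. Math. Pures Appl. 8 (1892), 101--186.

\bibitem{KKL} S. Kaliman, F. Kutzschebauch, M. Leuenberger, \emph{Complete algebraic vector fields on affine surfaces}, Internat. J. Math. 31 (2020), 2050018.

\bibitem{Ka} Y. Kawamata, \emph{Abundance theorem for minimal threefolds}, Invent. Math. 108 (1992), 229--246.

\bibitem{KMM} S. Keel, K. Matsuki, J. McKernan, \emph{Log abundance theorem for threefolds}, Duke Math. J. 75 (1994), 99--119; corrections, ibid. 122 (2004), 625--630.

\bibitem{Ko} J. Koll\'ar et al., \emph{Flips and abundance for algebraic threefolds}, Ast\'erisque 211 (1992).

\bibitem{KK} J. Koll\'ar, S. Kov\'acs, \emph{Log canonical singularities are Du Bois}, J. Amer. Math. Soc. 23 (2010), 791--813.

\bibitem{KM} J. Koll\'ar, S. Mori, \emph{Birational geometry of algebraic varieties}, Cambridge University Press, 1998.

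\bibitem{McQ1} M. McQuillan, \emph{Diophantine approximations and foliations}, Publ. Math. IH\'ES 87 (1998), 121--174.

\bibitem{McQ3} M. McQuillan, \emph{Semi-stable reduction of foliations}, IH\'ES preprint, 2005.

\bibitem{McQ2} M. McQuillan, \emph{Canonical models of foliations}, Pure Appl. Math. Q. 4 (2008), 877--1012.

\bibitem{MP} M. McQuillan, D. Panazzolo, \emph{Almost \'etale resolution of foliations}, J. Differential Geom. 95 (2013), 279--319.

\bibitem{Mi} Y. Miyaoka, \emph{Abundance conjecture for $3$-folds: case $\nu=1$}, Compositio Math. 68 (1988), 203--220.

\bibitem{RR} J. Rebelo, H. Reis, \emph{Integrability of vector fields and meromorphic solutions}, arXiv:2205.08626.

\bibitem{Ro} W. Rothstein, \emph{Ein neuer Beweis des Hartogsschen Hauptsatzes und seine Ausdehnung auf meromorphe Funktionen}, Math. Z. 53 (1950), 84--95.

\bibitem{Sh} B. Shiffman, \emph{Separate analyticity and Hartogs theorems}, Indiana Univ. Math. J. 38 (1989), 943--957.

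\bibitem{Sp} C. Spicer, \emph{Higher-dimensional foliated Mori theory}, Compos. Math. 156 (2020), 1--38.

\bibitem{St} W. Stoll, \emph{Value distribution and the lemma of the logarithmic derivative on polydiscs}, Internat. J. Math. Math. Sci. 6 (1983), 617--669.

\bibitem{Za} O. Zariski, \emph{Interpr\'etations alg\'ebrico-g\'eom\'etriques du quatorzi\`eme probl\`eme de Hilbert}, Bull. Sci. Math. 78 (1954), 155--168.

\end{thebibliography}

\end{document}
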